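\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dmu}{\partial_t^{(\mu)}}
\newcommand{\dms}{\partial_t^{(\mu)*}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Qb}{\overline{Q}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\cp}{cap}

\begin{document}
\begin{center}
{\bf\Large Wiener's criterion for evolution equations with distributed order time derivative and measurable coefficients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

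\begin{abstract}
We characterise the regular boundary points of an arbitrary bounded space-time domain for evolution equations with a distributed order time derivative and bounded measurable, uniformly elliptic coefficients. A point is regular if and only if the Wiener series formed with the level sets of the fundamental solution diverges. We also estimate the modulus of continuity at the boundary. The order one is admitted, so the result extends the criterion of Evans and Gariepy to all uniformly parabolic equations in divergence form, where it was known for $C^1$-Dini coefficients.
\end{abstract}

\section{Introduction and main result}
This paper is concerned with the boundary continuity of solutions to the Dirichlet problem
\begin{equation}\label{prob}
\dmu u-\divv\big(A(t,x)Du\big)=0\ \mbox{ in }\Omega,\qquad u=f\ \mbox{ in }\R^{1+N}\setminus\Omega .
\end{equation}
Here $N\ge1$, $\Omega$ is any bounded open subset of space-time, $f$ is bounded and continuous, and $Du$ is the spatial gradient. The matrix $A$ is only measurable, bounded and uniformly elliptic. It need not be symmetric.

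The time derivative is determined by a finite Borel measure $\mu\not\equiv0$ on $(0,1]$. We put
\[
k(t)=\int_{(0,1)}\frac{t^{-\alpha}}{\Gamma(1-\alpha)}\,d\mu(\alpha),\qquad n=-\dot k,
\]
\[
\dmu u(t)=\mu(\{1\})\,\partial_tu(t)+\int_0^\infty\big(u(t)-u(t-s)\big)n(s)\,ds .
\]
If $\mu(\{1\})=0$ and $u=u_0$ for $t\le0$, this is the distributed order Caputo derivative $\partial_t[k*(u-u_0)]$. For $\mu=\delta_1$ it is $\partial_t u$. In that case only $f|_{\partial\Omega}$ matters, and \eqref{prob} is the classical parabolic Dirichlet problem.

The interior De Giorgi--Nash--Moser theory for fractional time derivatives is due to Zacher \cite{Zhol,Zharn} for a single order, and to Kubica, Ryszewska and Zacher \cite{KRZ,KRZ2} for distributed orders and more general kernels. It leaves open at which boundary points a solution attains its data. For elliptic equations this was decided by Wiener \cite{Wie}, and for measurable coefficients by Littman, Stampacchia and Weinberger \cite{LSW}.

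For evolution equations the question is harder, even without memory. By Petrowsky's examples \cite{Pet}, $\partial_t-\Delta$ and $\partial_t-2\Delta$ have different regular points, so a criterion has to depend on the individual operator. For the heat equation, Lanconelli \cite{Lan} (necessity) and Evans and Gariepy \cite{EG} (sufficiency) showed that regularity is equivalent to the divergence of a series of capacities, taken between consecutive level surfaces of the heat kernel. This was extended to smooth coefficients by Garofalo and Lanconelli \cite{GL}, and to $C^1$-Dini coefficients by Fabes, Garofalo and Lanconelli \cite{FGL}. Recently Kim \cite{Kim} gave a short, quantitative proof for the heat equation, and Garofalo \cite{Gar} treated Kolmogorov equations. For rough operators there are sufficient tests and necessary tests based on Gaussian bounds, see Lanconelli, Tralli and Uguzzoni \cite{LTU} and Jung, Kim and Lee \cite{JKL}. There are also criteria of Landis type \cite{Lnd,TU}, which use equilibrium potentials in place of capacities. To the best of our knowledge, the Evans--Gariepy criterion for measurable coefficients has remained open, and no analogue is known for fractional time derivatives, even if $A=I$.

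We prove the criterion for every $\mu$ and every $A$. The proofs in \cite{EG,GL,FGL} rest on mean value formulas and on a Harnack inequality which holds up to the top of the level sets of the fundamental solution. For measurable $A$ the shape of these sets is unknown. We show instead that the fundamental solution is unlikely to decrease by a large factor along the paths of the associated Markov process (Lemma~\ref{maxlem}). The usual Harnack inequality gives this at each single scale. The scales can be summed because of H\"older continuity: a positive solution which oscillates at a small scale has to grow at all larger scales. Memory causes a second difficulty. The Harnack inequality fails in general \cite{DKSZ}, and for $N\ge4$ the fundamental solution is infinite on a half-line. We deal with this by time reversal.

We assume that $A:\R^{1+N}\to\R^{N\times N}$ is Borel measurable and that, for some $\nu,\Lambda>0$ and all $(t,x)$,
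\begin{itemize}
\item[\bf(H1)] $\sum_{i,j}|a_{ij}(t,x)|^2\le\Lambda^2$;
\item[\bf(H2)] $(A(t,x)\xi|\xi)\ge\nu|\xi|^2$ for all $\xi\in\R^N$.
\end{itemize}
Coefficients given only on $\Omega$ may be extended in any way that preserves (H1) and (H2).

A bounded Borel function $u$ on $\R^{1+N}$ is a \emph{weak solution (supersolution)} in $\Omega$ with right-hand side $h$ if $Du\in L_{2,loc}(\Omega)$ and
\[
\int_{\R^{1+N}}\Big(u\,\dms\eta+(ADu|D\eta)\Big)\,dxdt=(\ge)\int_\Omega h\eta\,dxdt
\]
for all $0\le\eta\in C_c^\infty(\Omega)$. Here $\dms$ is the formal adjoint of $\dmu$, and $h=0$ unless stated otherwise. Let $\UU_f$ be the set of weak supersolutions $v$ which are continuous in $\Omega$ and satisfy $v\ge f$ outside $\Omega$ and $\liminf_{\Omega\ni z\to\zeta}v(z)\ge f(\zeta)$ for all $\zeta\in\partial\Omega$. The \emph{Perron solution} of \eqref{prob} is given by $u_f=\inf\UU_f$ in $\Omega$ and $u_f=f$ outside. It is a weak solution and is continuous in $\Omega$. For $\mu=\delta_1$ it is the usual Perron--Wiener--Brelot solution (Section~\ref{perronsec}). A point $z_0\in\partial\Omega$ is \emph{regular} if $u_f(z)\to f(z_0)$ as $\Omega\ni z\to z_0$, for every bounded continuous $f$.

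We use the cylinders of \cite{KRZ}. Let
\[
\phi(p)=\int_{(0,1]}p^\alpha\,d\mu(\alpha),\qquad \Psi(t)=\phi(1/t)^{-1/2},\qquad \Phi=\Psi^{-1},
\]
with $\Psi(0)=0$. For $z=(t,x)$ and $\zeta=(t',y)$ put $d(z,\zeta)=\max\{\Psi(|t-t'|),|x-y|\}$ and $Q_R(z)=\{\zeta:d(z,\zeta)<R\}$. If $\mu=\delta_\alpha$, then $\Phi(r)=r^{2/\alpha}$.

Let $G(z,\zeta)$ be the fundamental solution, which is constructed in Section~\ref{fundsec}. For $\mu=\delta_1$ it is the one of Aronson \cite{Aro}. The capacity of a compact set $K$ is
\[
\Cp(K)=\sup\Big\{\pi(K):\ \pi\ge0\mbox{ a measure on }K,\ \int G(\cdot,\zeta)\,d\pi(\zeta)\le1\Big\}.
\]
The supremum is attained by the equilibrium measure $\pi_K$. The capacity of a Borel set is the supremum of the capacities of its compact subsets. Fix $z_0=(t_0,x_0)$ and set
\[
L_m=\{\zeta:\ 2^m\le G(z_0,\zeta)<2^{m+1}\},\qquad \W(F)=\sum_{m\in\mathbb Z}2^m\Cp(F\cap L_m),
\]
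\[
\Sigma_R=\{\zeta:\ R/2<d(z_0,\zeta)\le R\}.
\]
Our key estimate is the following.

\begin{theorem}\label{capthm}
Suppose (H1) and (H2) hold. There is $c=c(N,\nu,\Lambda,\mu)>0$ such that for all $R\in(0,1]$ and all compact $K\subset\Sigma_R\cap\{t<t_0\}$,
\[
c\,\W(K)\le\int G(z_0,\zeta)\,d\pi_K(\zeta)\le2\,\W(K).
\]
\end{theorem}

It leads to a boundary estimate of the kind proved by Maz'ya \cite{Maz} for elliptic equations; compare \cite{Kim,JKL}.

\begin{theorem}\label{modthm}
Suppose (H1) and (H2) hold, and let $z_0\in\partial\Omega$. There are $c,C>0$, depending only on $N,\nu,\Lambda,\mu$, such that for $0<r<R\le1$, $z\in\Omega\cap\Qb_r(z_0)$ and every bounded continuous $f$,
\[
|u_f(z)-f(z_0)|\le\sup_{\Qb_R(z_0)\setminus\Omega}|f-f(z_0)|+C\|f\|_\infty\, e^{-c\W(E_{r,R})},
\]
where $E_{r,R}=\{\zeta\notin\Omega:\ r<d(z_0,\zeta)\le R\}$.
\end{theorem}

The main result is Wiener's criterion.

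\begin{theorem}\label{main}
Let $\mu\not\equiv0$ be a finite Borel measure on $(0,1]$, let $\Omega\subset\R^{1+N}$ be bounded and open, and suppose (H1) and (H2) hold. A point $z_0\in\partial\Omega$ is regular if and only if
\begin{equation}\label{wiener}
\sum_{m=0}^\infty2^m\,\Cp\Big(\big\{\zeta\in\Qb_1(z_0)\setminus\Omega:\ 2^m\le G(z_0,\zeta)<2^{m+1}\big\}\Big)=\infty .
\end{equation}
\end{theorem}

For $\mu=\delta_1$ we have $L_m\subset\Qb_1(z_0)$ for large $m$, so \eqref{wiener} is the condition of \cite{EG,GL,FGL}. In cylinders, which are the domains considered in \cite{KRZ}, regularity depends neither on $A$ nor on $\mu$. For the heat equation this is a classical theorem of Tikhonov. We write $\cp$ for the Newtonian capacity.

\begin{corollary}\label{cyl}
Let $N\ge3$, $\Omega=(0,t_1)\times\mathcal O$ and $z_0\in(0,t_1]\times\partial\mathcal O$. Put $C_j=\{x\notin\mathcal O:2^{-j-1}\le|x-x_0|\le2^{-j}\}$. Then $z_0$ is regular if and only if $\sum_{j\ge0}2^{j(N-2)}\cp(C_j)=\infty$, that is, if and only if $x_0$ is regular for the Laplacian in $\mathcal O$.
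\end{corollary}

Section 2 contains auxiliary results on the kernels, the fundamental solution and the Perron solution. Theorem~\ref{capthm} is proved in Section 3, and the remaining results in Section 4.

\section{Preliminaries}
Positive constants $c,C$ may change from line to line and depend only on $N,\nu,\Lambda,\mu$. We write $a\asymp b$ if $cb\le a\le Cb$.

\subsection{Properties of the kernels and cylinders}
Put $t_*=\Phi(4)$ and fix $\gamma>0$ with $\mu([\gamma,1])>0$. For $t\le t_*$ we have $\phi(1/t)\le C\int_{[\gamma,1]}t^{-\alpha}d\mu$. Hence, for $0<\lambda\le1$,
\begin{equation}\label{scal}
\lambda\Psi(t)^2\le\Psi(\lambda t)^2\quad(t>0),\qquad \Psi(\lambda t)^2\le C\lambda^\gamma\Psi(t)^2\quad(t\le t_*).
\end{equation}
In particular $\Phi(\lambda r)\le\lambda^2\Phi(r)$ for all $r$, and $\Phi(r)\le C\Phi(r/2)$ for $r\le4$. We use these two facts without further mention.

The function $tn(t)$ is nonincreasing and $t^2n(t)$ is nondecreasing. The measure $\varpi=\mu(\{1\})\delta_0+tn(t)\,dt$ has Laplace transform $\phi'$, and $p\phi'(p)\le\phi(p)$. Therefore
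\begin{equation}\label{nbound}
t^2n(t)\le\varpi([0,t])\le e\,\phi'(1/t)\le e\,t\,\Psi(t)^{-2}.
\end{equation}

Let $(S_s)_{s\ge0}$ be the subordinator with $\E e^{-pS_s}=e^{-s\phi(p)}$. It is strictly increasing, since $\phi$ is unbounded. Markov's inequality for $e^{-S_s/t}$ and for $1-e^{-S_s/t}$ gives
\begin{equation}\label{Stail}
\PP(S_s\le t)\le e^{1-s/\Psi(t)^2},\qquad \PP(S_s\ge t)\le2s/\Psi(t)^2 .
\end{equation}
As $\phi$ is a complete Bernstein function, for $\theta\ge0$ the function $1/(\theta+\phi)$ is the Laplace transform of a completely monotone kernel $l_\theta$ \cite[Theorem 7.3]{SSV}. Thus
\[
\int_0^\infty e^{-\theta s}\,\PP(S_s\in dt)\,ds=l_\theta(t)\,dt .
\]
We write $l=l_0$. These are the kernels $l$ and $r_\theta$ of \cite{KRZ}. We have
\begin{equation}\label{lest}
\int_0^tl\asymp\Psi(t)^2\quad(t>0),\qquad l(t)\asymp\Psi(t)^2/t\quad(t\le t_*).
\end{equation}
The first relation follows from \eqref{Stail}, and the upper bound in the second from monotonicity. By \eqref{scal} there is $\lambda\in(0,1)$ such that $t\,l(\lambda t)\ge\int_{\lambda t}^tl\ge\frac12\int_0^tl$ for $t\le t_*$. This gives the lower bound on $(0,\lambda t_*]$. On $[\lambda t_*,t_*]$ it holds because $l(t_*)>0$.

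Disintegrate $\PP(S_s\in dt)\,ds=\Pi_t(ds)\,dt$. By Laplace transformation, for a.a.\ $t$,
\[
\int e^{-\theta s}\,\Pi_t(ds)=l_\theta(t)\quad(\theta\ge0),\qquad \int s^i\,\Pi_t(ds)=i!\,l^{*(i+1)}(t)\quad(i\in\mathbb N_0).
\]

\begin{lemma}\label{Pilem}
For a.a.\ $t\le t_*$ the following hold with $R=\Psi(t)$.
\begin{itemize}
\item[(a)] $\int s^i\,\Pi_t(ds)\le C(i)R^{2i+2}/t$ for $i\in\mathbb N_0$, and $\Pi_t([cR^2,CR^2])\ge cR^2/t$.
\item[(b)] $\Pi_t(ds)\ge\frac12n(t)\,s\,ds$ on $(0,R^2/4)$.
\item[(c)] $\Pi_t((0,\rho^2])\le C\rho^4n(t)+C(\rho/R)^{N+1}R^2/t$ for all $\rho>0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By monotonicity, $l^{*(i+1)}(t)\le(i+1)\,l(\frac t{i+1})(\int_0^tl)^i$ and $(l*l)(t)\ge l(t)\int_0^tl$. With \eqref{lest} this gives the moment bounds and $\int s\,\Pi_t(ds)\ge cR^4/t$. By the bounds for $i=0$ and $i=2$, the ranges $s<\ve R^2$ and $s>R^2/\ve$ contribute at most $C\ve R^4/t$ to this integral. Now take $\ve$ small.

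(b) Differentiating $e^{-s\phi(p)}$ shows that $t\,\PP(S_s\in dt)=s\,(\PP(S_s\in\cdot)*\varpi)(dt)$. Since $tn(t)$ is nonincreasing, $\PP(S_s\in dt)\ge s\,n(t)\,\PP(S_s<t)\,dt$. It remains to apply \eqref{Stail}.

(c) Let $\theta=\rho^{-2}$, so that $\Pi_t((0,\rho^2])\le e\,l_\theta(t)$. Differentiating $1/(\theta+\phi)$ gives $t\,l_\theta=l_\theta*l_\theta*\varpi$. In this convolution one of the three variables is at least $t/3$. Using $\int_0^\infty l_\theta=\rho^2$ and \eqref{nbound}, we get
\[
l_\theta(t)\le3\rho^4n(t)+6\rho^2\Psi(t)^{-2}\,l_\theta(t/3).
\]
Put $F(t)=\rho^4n(t)+\rho^{N+1}\Psi(t)^{1-N}/t$. Then $F(t/3)\le C_1F(t)$ with $C_1=C_1(N)$. If $12C_1\rho^2\ge\Psi(t)^2$, then $l_\theta(t)\le l(t)\le CF(t)$. Otherwise
\[
\frac{l_\theta(t)}{F(t)}\le3+\frac12\,\frac{l_\theta(t/3)}{F(t/3)} .
\]
After finitely many iterations we reach the first case. Hence $l_\theta\le CF$ on $(0,t_*]$.
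\end{proof}

For $0<t\le t_*$ and $\rho\ge0$ define
\[
H(t,\rho)=\frac{\Psi(t)^{2-N}}{t}+\int_{\rho\wedge\Psi(t)}^{\Psi(t)}n(t)\,r^{3-N}\,dr,\qquad b(R)=H(\Phi(R),R)=\frac{R^{2-N}}{\Phi(R)} .
\]
By \eqref{nbound}, $n(t)\Psi(t)^{4-N}\le e\Psi(t)^{2-N}/t$. It follows that $H$ changes by a bounded factor when $t$ and $\rho$ do. Moreover,
\begin{equation}\label{Hgrow}
H(t,\rho)\le H(t,\rho')\le C(\rho/\rho')^{(N-3)_+}H(t,\rho),\qquad0<\rho'\le\rho .
\end{equation}
Indeed, for $N\le3$ the first term of $H$ dominates the second. For $N\ge4$ we use $\int_{\rho'}^\rho r^{3-N}dr\le(\rho/\rho')^{N-3}\rho^{4-N}$ and $n(t)\rho^{4-N}\le CH(t,\rho)$.

\subsection{The fundamental solution}\label{fundsec}
Let $a(s,x)$ satisfy (H1) and (H2). Let $p_a(s,x;s',y)$, $s<s'$, be the fundamental solution of $-\partial_s-\divv(aD\,\cdot)$ in the variables $(s,x)$. We recall the following from Nash \cite{Nash} and Aronson \cite{Aro}. The function $p_a$ is a transition probability density. In $(s',y)$ it is the fundamental solution of the adjoint operator. It depends continuously on $a$ with respect to convergence in $L_{1,loc}$. For some $\kappa_0\in(0,1)$,
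\begin{equation}\label{gauss}
cs^{-N/2}e^{-C|x-y|^2/s}\le p_a(0,x;s,y)\le Cs^{-N/2}e^{-c|x-y|^2/s},
\end{equation}
\begin{equation}\label{nash}
\int|p_a(0,x;s,y)-p_a(0,x';s,y)|\,dy\le C\big(|x-x'|/\sqrt s\big)^{\kappa_0}.
\end{equation}
Consequently the Markov process $X$ with these transition densities, started at $x$, has continuous paths and satisfies
\begin{equation}\label{Xmax}
\PP\Big(\sup_{s'\le s}|X_{s'}-x|\ge r\Big)\le Ce^{-cr^2/s}.
\end{equation}

Given $z=(t,x)$, we first sample $S$. We then let $X$ be this process with $a(s,\cdot)=A(t-S_s,\cdot)$, and put $Z_s=(t-S_s,X_s)$. Subordination is the standard tool for time-independent coefficients \cite{Chen,CKKW}. Coefficients evaluated along the subordinator appear in \cite{Mag}. By the independence of the increments of $S$, the process $Z$ is Markov with semigroup
\[
P_sh(t,x)=\E\int p_{A(t-S_\cdot,\cdot)}(0,x;s,y)\,h(t-S_s,y)\,dy .
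\]
Since $l_1\in L_1(\R_+)$, as $t'\to t$ we have $A(t'-S_\cdot,\cdot)\to A(t-S_\cdot,\cdot)$ in $L_{1,loc}$, in probability. Together with \eqref{gauss}, this shows that $(P_s)$ is a Feller semigroup on $C_0(\R^{1+N})$. So $Z$ is a Hunt process.

Define $\hat Z_s=(t+S_s,\hat X_s)$ in the same way, using $A^T(t+S_s,\cdot)$. Reversing the path of $S$ on $[0,s]$ preserves its law. Substituting $t'=t-S_s$, we therefore obtain $\int h_1P_sh_2\,dz=\int h_2\hat P_sh_1\,dz$. Every statement about $Z$ has a counterpart for $\hat Z$.

Let $U^\theta=\int_0^\infty e^{-\theta s}P_s\,ds$ and $U=U^0$. By \eqref{gauss}, $U(z,\cdot)$ has a density. At a.a.\ points $(t-\tau,y)$ with $\tau>0$, this density lies between
\begin{equation}\label{subord}
c\int s^{-N/2}e^{-C|x-y|^2/s}\,\Pi_\tau(ds)\quad\mbox{and}\quad C\int s^{-N/2}e^{-c|x-y|^2/s}\,\Pi_\tau(ds),
\end{equation}
and it vanishes for $\tau<0$. The upper kernel is translation invariant, and its integral in $y$ is $Cl(\tau)$. Hence, by the Feller property and approximation, $U^\theta h$ is continuous for bounded Borel $h$ and $\theta>0$. The same holds for $\theta=0$ if $h$ vanishes for all sufficiently negative times, and $Uh$ is bounded if $h$ has compact support.

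Thus the duality theory of \cite[Chapter VI]{BG} applies. Put $T_F=\inf\{s>0:Z_s\in F\}$ and $\sigma_O=\inf\{s\ge0:Z_s\notin O\}$. We use the following facts, see \cite[VI.1.4, VI.1.16, Sections VI.4 and I.10]{BG}.
\begin{itemize}
\item[(P1)] $U$ has a unique kernel $G(z,\zeta)$ which is excessive for $Z$ in $z$ and excessive for $\hat Z$ in $\zeta$.
\item[(P2)] (Hunt's switching identity.) For every Borel set $F$ and all $z,\zeta$,
\[
\E_z\big[G(Z_{T_F},\zeta);T_F<\infty\big]=\hat\E_\zeta\big[G(z,\hat Z_{\hat T_F});\hat T_F<\infty\big].
\]
\item[(P3)] Every compact set $K$ carries a measure $\pi_K$ of mass $\Cp(K)$ such that $\PP_z(T_K<\infty)=\int G(z,\zeta)\,d\pi_K(\zeta)$ for all $z$.
\item[(P4)] For Borel $F$, $\PP_z(T_F<\infty)$ is the supremum of $\PP_z(T_K<\infty)$ over compact $K\subset F$.
\end{itemize}
An excessive function $v$ is the increasing limit of the continuous functions $\theta U^\theta(v\wedge\theta)$. The measures $\theta U^\theta(z,\cdot)$ are absolutely continuous and converge to $\delta_z$. Therefore $v$ is lower semicontinuous and equals its essential lower limit at every point. This applies to $G(z,\cdot)$. In particular $G(z,\zeta)=0$ unless $\zeta$ is strictly earlier than $z$.

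Bounds of the next type are known for time-independent coefficients, see \cite{CKKW}.

\begin{lemma}\label{Glem}
Let $z=(t,x)$ and $\zeta=(t-\tau,y)$ with $0<\tau\le t_*$. Then
\begin{align}
G(z,\zeta)&\le C\,H\big(\tau\vee\Phi(\rho),\rho\big)&&\mbox{if }\ 0\le\rho\le|x-y|\wedge4,\label{Gup}\\
G(z,\zeta)&\ge c\,e^{-C|x-y|^2/\rho^2}H(\tau,\rho)&&\mbox{if }\ 0<\rho\le\Psi(\tau).\label{Glow}
\end{align}
\end{lemma}
\begin{proof}
By the preceding remark it suffices to estimate the integrals in \eqref{subord} almost everywhere. Let $R=\Psi(\tau)$.

If $\rho\ge R$, the upper integrand is at most $C(i)s^i\rho^{-N-2i}$. Choose $i$ with $(i+1)\gamma\ge1$. By Lemma~\ref{Pilem}(a) and \eqref{scal}, the integral is at most $C\rho^{2-N}(R/\rho)^{2i+2}/\tau\le Cb(\rho)$. If $\rho<R$, the integrand is at most
\[
C(\sqrt s\vee\rho)^{-N}\le CR^{-N}+C\int_\rho^R1_{\{s\le r^2\}}\,r^{-N-1}\,dr ,
\]
and Lemma~\ref{Pilem}(a),(c) give \eqref{Gup}.

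For \eqref{Glow}, restricting the lower integral to $[cR^2,CR^2]$ yields the first term of $H$, by Lemma~\ref{Pilem}(a). Restricting it to $[\rho^2/4,R^2/4]$ yields the second term, by Lemma~\ref{Pilem}(b).
\end{proof}

\subsection{Hitting probabilities and interior continuity}
\begin{lemma}\label{hit}
Let $z=(t,x)$, $z_1=(t_1,x_1)$ and $\lambda,\rho,R,s>0$.
\begin{itemize}
\item[(a)] $\PP_z\big(|X_{s'}-x|\ge\lambda\rho\mbox{ for some $s'$ with }S_{s'}\le\Phi(\rho)\big)\le Ce^{-c\lambda}$.
\item[(b)] If $d(z,z_1)\le R/2$, then $\PP_z(\sigma_{Q_R(z_1)}\le s)\le Cs/R^2$.
\item[(c)] If $N\ge3$, then $\PP_z(|X_{s'}-x_1|\le\rho\mbox{ for some }s'\ge0)\le C(\rho/|x-x_1|)^{N-2}$.
\item[(d)] If $t\le t_1+\Phi(1)$ and $R=d(z,z_1)\wedge1$, then $\PP_z(Z_{s'}\in\Qb_\rho(z_1)\mbox{ for some }s'\ge0)\le C\rho/R$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), apply \eqref{Stail} and \eqref{Xmax} at time $\lambda\rho^2$. For (b), apply them at time $s$ and note that $\Phi(R)-\Phi(R/2)\ge\Phi(R/2)$.

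If $v$ is excessive and $v\ge1$ on a closed set, then $Z$ enters that set with probability at most $v(z)$. For $N\ge3$ and $\psi=\psi(y)\ge0$, \eqref{gauss} gives
\begin{equation}\label{newton}
U\psi(t,x)\asymp\int|x-y|^{2-N}\psi(y)\,dy .
\end{equation}
Taking $\psi=C\rho^{-2}1_{B_\rho(x_1)}$ proves (c).

In (d) we may assume $\rho\le R/8$. By (b), $v=U1_{Q_{2\rho}(z_1)}\ge c\rho^2$ on $\Qb_\rho(z_1)$. Let $\zeta=(t-\tau,y)\in Q_{2\rho}(z_1)$ with $\tau>0$. Then $\tau\le2\Phi(R)$, and either $|x-y|\ge R/2$ or $\tau\ge\Phi(R)/2$. By \eqref{Gup} and \eqref{Hgrow},
\[
G(z,\zeta)\le Cb(R)\big(1+R/|x-y|\big)^{(N-3)_+}.
\]
Hence $\rho^{-2}v(z)\le C\frac{\Phi(\rho)}{\Phi(R)}(\rho/R)^{N-2-(N-3)_+}\le C\rho/R$.
\end{proof}

We call a bounded Borel function $u$ \emph{harmonic} in an open set $O$ if $u(z)=\E_zu(Z_{s\wedge\sigma_O})$ for all $z\in O$ and $s>0$. We need the interior H\"older estimate (cf.\ \cite{Nash,KRZ}) in the following form.

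\begin{lemma}\label{holder}
Let $\kappa=\kappa_0/4$. If $u$ is harmonic in $Q_R(z_1)$, then
\[
|u(z)-u(z_1)|\le C\big(d(z,z_1)/R\big)^\kappa\sup|u|\qquad\mbox{for all }z.
\]
\end{lemma}
\begin{proof}
Assume $|u|\le1$. All cylinders are centred at $z_1$. By Lemma~\ref{hit}(b), $|u-P_su|\le Cs/R^2$ in $Q_{R/2}$. Using \eqref{nash} with $s=R|x-x'|$, we get
\[
|u(t,x)-u(t,x')|\le C(|x-x'|/R)^{2\kappa}\quad\mbox{in }Q_{R/2}.
\]
For $(t,x)\in Q_{R/4}$, this and Lemma~\ref{hit}(b) allow us to replace $X_s$ by $x$ in $P_su$. We obtain $|u(t,x)-\E u(t-S_s,x)|\le C(s/R^2)^\kappa$ for all $s>0$. Integration against $\theta e^{-\theta s}ds$ gives
\[
\Big|u(t,x)-\theta\int_0^\infty l_\theta(\tau)u(t-\tau,x)\,d\tau\Big|\le C(\theta R^2)^{-\kappa}.
\]
Since $l_\theta$ is nonincreasing, the integral term changes by at most $2\theta\int_0^{\Phi(r)}l\le C\theta r^2$ when $t$ changes by $\Phi(r)$. Choose $\theta=1/(rR)$. This proves the claim in $Q_{R/4}$, and outside $Q_{R/4}$ it is trivial.
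\end{proof}

\subsection{Weak solutions and the Perron solution}\label{perronsec}
Let $u$ be a weak subsolution with bounded right-hand side $h$, and let $u^\ve$ be its mollification in time. For $\lambda\in\R$, convexity gives $(u^\ve-\lambda)_+\dmu u^\ve\ge\frac12\dmu(u^\ve-\lambda)_+^2$. Test the mollified equation with $\eta^2(u^\ve-\lambda)_+$, where $\eta\in C_c^\infty(\Omega)$, and let $\ve\to0$. This yields
\begin{equation}\label{cacc}
\int\big(ADu\,|\,D(\eta^2(u-\lambda)_+)\big)\le\int h\eta^2(u-\lambda)_+-\frac12\int(u-\lambda)_+^2\,\dms(\eta^2).
\end{equation}
We draw two conclusions. First, $\lambda=-\sup|u|$ gives a local $L_2$-bound for $Du$. Thus the class of weak solutions is closed under bounded pointwise convergence of $u$ and $h$, and values at times later than $\Omega$ play no role in this. Second, if $\{u\ge\lambda\}$ is a compact subset of $\Omega$, the same computation works with $\eta\equiv1$. For $h=0$ it then gives $u\le\lambda$ a.e.

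\begin{lemma}\label{weak}
If $h$ is a bounded Borel function with compact support, then $u=Uh$ is a weak solution in $\R^{1+N}$ with right-hand side $h$.
\end{lemma}
\begin{proof}
Fix $t$. With $a=A(t-S_\cdot,\cdot)$, put
\[
W(s,x)=\int_s^\infty\!\!\int p_a(s,x;s',y)\,h(t-S_{s'},y)\,dy\,ds'.
\]
This is the energy solution of $-\partial_sW-\divv(aDW)=h(t-S_s,\cdot)$. It vanishes after the time $s_*$ at which $t-S_s$ falls below the support of $h$. Its energy is bounded by a multiple of $s_*^2$, which is integrable by \eqref{Stail}.

The conditional expectation of $W(s,\cdot)$ given $(S_{s'})_{s'\le s}$ is $u(t-S_s,\cdot)$. By Jensen's inequality, $\int_0^\infty l(\tau)\|Du(t-\tau)\|_{L_2}^2\,d\tau<\infty$. Now test the equation for $W$ with $\psi\in C_c^\infty(\R^N)$, integrate over $s>0$ and take expectations. We find
\[
\int u(t,x)\psi(x)\,dx=\int_0^\infty l(\tau)\int\big(h\psi-(ADu|D\psi)\big)(t-\tau,x)\,dx\,d\tau .
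\]
Convolution with $l$ inverts $\dmu$, because the Laplace transform of $l$ is $1/\phi$. The claim follows.
\end{proof}

This justifies calling $G$ the fundamental solution. Since $\Omega$ is bounded, $\sigma_\Omega<\infty$ almost surely. Put $\HH f(z)=\E_zf(Z_{\sigma_\Omega})$.

\begin{prop}\label{perron}
For bounded continuous $f$ we have $u_f=-u_{-f}=\HH f$. This function is continuous in $\Omega$ and is a weak solution there.
\end{prop}
\begin{proof}
The function $\HH f$ is continuous in $\Omega$ by Lemma~\ref{holder}. If $v\in\UU_f$ and $v'\in\UU_{-f}$, then $\{-v-v'\ge\lambda\}$ is a compact subset of $\Omega$ for each $\lambda>0$. Hence $u_f+u_{-f}\ge0$. It remains to show that $\HH f$ is a weak solution and that $u_f\le\HH f$.

\emph{Step 1.} Let $f=Uh$ with $0\le h\in C_c(\R^{1+N})$. Let $O_\delta$ be the open Euclidean $\delta$-neighbourhood of $\R^{1+N}\setminus\Omega$. Let $\xi$ be an independent exponential variable with mean $1/\theta$, and let $\sigma$ be the instant at which the time spent by $Z$ in $O_\delta$ reaches $\xi$. Put
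\[
v(z)=\E_zf(Z_\sigma)=\E_z\int_\sigma^\infty h(Z_s)\,ds\le f(z).
\]
The Feynman--Kac formula gives $v=U(\theta1_{O_\delta}(f-v))$. So $v$ is continuous and excessive. By Lemma~\ref{weak} and approximation, it is a weak supersolution in $\Omega$ and a weak solution in $\Omega\setminus\overline{O_\delta}$.

For $z\notin\Omega$ we have $\E_z\sigma\le1/\theta+\PP_z(\sigma_{O_\delta}\le\xi)\sup U1_\Omega$. By Lemma~\ref{hit}(b) this tends to zero uniformly as $\theta\to\infty$. We may thus choose $\theta$ such that $v=v_\delta\ge f-\delta$ outside $\Omega$. If $\sigma_\delta$ denotes the entrance time into $O_\delta$, then
\[
\HH f(z)-\delta\le\HH v_\delta(z)\le v_\delta(z)\le\E_z\int_{\sigma_\delta}^\infty h(Z_s)\,ds .
\]
By quasi-left continuity, $\sigma_\delta\uparrow\sigma_\Omega$ as $\delta\downarrow0$. Hence $v_\delta\to\HH f$ pointwise, and $\HH f$ is a weak solution in $\Omega$.

\emph{Step 2.} Let $f=f^1-f^2$ with $f^1,f^2$ as in Step 1, and let $v_\delta$ correspond to $f^1$. Since $\HH f^2\le f^2$, we have $v_\delta+\delta-\HH f^2\in\UU_f$. Thus $u_f\le\HH f$.

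\emph{Step 3.} Fix $t^*$ with $\overline\Omega\subset\{t<t^*\}$. For $f\in C_c(\R^{1+N})$ we have $\theta U^\theta f\to f$ uniformly. Moreover $\theta U^\theta f=Uh$, where $h=\theta(f-\theta U^\theta f)$ belongs to $C_0$ and vanishes for very negative times. Cutting $h$ off outside a large ball changes $Uh$ uniformly little on $\{t\le t^*\}$.

Consequently, on $\{t\le t^*\}$ every bounded continuous $f$ is the bounded and locally uniform limit of functions $f_i$ as in Step 2. So $\HH f$ is a weak solution in $\Omega$. By \eqref{Stail} and the continuity of $X$, the laws of $Z_{\sigma_\Omega}$ are tight, uniformly in $z\in\overline\Omega$. Hence $\ve_i=\sup_{\overline\Omega}|\HH(f-f_i)|\to0$. As $\HH(f-f_i)+2\ve_i\in\UU_{f-f_i}$, we conclude that $u_f\le u_{f_i}+\HH(f-f_i)+2\ve_i\le\HH f+2\ve_i$.
\end{proof}

For $\mu=\delta_1$ the elements of $\UU_f$ are upper functions in the usual sense. The identity $u_f=-u_{-f}$ therefore identifies $u_f$ with the Perron--Wiener--Brelot solution.

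\section{Proof of the capacitary estimate}
From now on we translate so that $x_0=0$, and we describe points by $(\tau,x)$ with $\tau=t_0-t$. Thus $\tau$ increases along $Z$ and decreases along $\hat Z$. We write $g=G(z_0,\cdot)$ and $Q_R=Q_R(z_0)$. The function $g$ vanishes for $\tau\le0$ and is positive for $0<\tau\le t_*$.

By (P3) and (P4), every Borel set $F\subset L_m$ satisfies
\begin{equation}\label{level}
2^m\Cp(F)\le\PP_{z_0}(T_F<\infty)\le2^{m+1}\Cp(F).
\end{equation}
If $K\subset\{g=\infty\}$ is compact, then (P3) forces $\pi_K=0$. So $\{g=\infty\}$ is almost surely never hit. For $R\le1$, Lemma~\ref{Glem} gives
\begin{align}
g(\tau,x)&\le Cb(R)&&\mbox{if }\ \tau\le\Phi(R),\ |x|\ge R/4,\label{far}\\
g(\tau,x)&\asymp H(\Phi(R),|x|)\ge b(R)&&\mbox{if }\ \Phi(R/2)\le\tau\le\Phi(R),\ |x|\le R.\label{near}
\end{align}

\subsection{A Harnack inequality away from the axis}
The next lemma follows from Lemma~\ref{Glem} by sweeping, a standard device in potential theory.

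\begin{lemma}\label{harn}
Let $0<\tau<\tau'\le\Phi(1)$ and $r:=\Psi(\tau'-\tau)\le4|x|$. Then for all $x'\in\R^N$,
\[
g(\tau',x')\ge c\,e^{-C|x'-x|^2/r^2}g(\tau,x).
\]
\end{lemma}
\begin{proof}
Let $\rho=r/8$ and $F=\R\times\overline{B_\rho(x)}$. Let $\omega$ be the law of $Z_{T_F}$ on $\{T_F<\infty\}$ under $\PP_{z_0}$. Since $\rho\le|x|/2$ and $X$ is continuous, $\omega$ is carried by $(0,\infty)\times\partial B_\rho(x)$. By (P1) and (P2),
\[
\int G(z'',\zeta)\,d\omega(z'')\le g(\zeta)\quad\mbox{for all }\zeta,
\]
with equality in the interior of $F$, and in particular at $(\tau,x)$.

It is therefore enough to compare the kernels for $z''=(\tau'',x'')$ with $0<\tau''<\tau$ and $|x''-x|=\rho$. By Lemma~\ref{Glem},
\begin{align*}
G(z'',(\tau,x))&\le CH\big((\tau-\tau'')\vee\Phi(\rho),\rho\big),\\
G(z'',(\tau',x'))&\ge c\,e^{-C|x'-x''|^2/\rho^2}H(\tau'-\tau'',\rho).
\end{align*}
The two values of $H$ are comparable, because $\tau'-\tau''=\tau-\tau''+\Phi(8\rho)$. Finally, $|x'-x''|\le|x'-x|+\rho$.
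\end{proof}

\subsection{A maximal inequality for the fundamental solution}
The following lemma takes the place of the strong Harnack inequality of \cite{EG,GL,FGL}.

\begin{lemma}\label{maxlem}
Let $R\le1$, let $z_1=(\tau_1,x_1)\in\Sigma_R$ with $\tau_1>0$, and let $\vartheta\ge0$. Put
\[
F=\big\{\zeta\in\Qb_R:\ g(\zeta)\le2^{-\vartheta}\min\{g(z_1),b(R)\}\big\}.
\]
Then $\PP_{z_1}(T_F<\infty)\le Ce^{-c\sqrt\vartheta}$.
\end{lemma}
\begin{proof}
We may assume that $\vartheta$ exceeds a large constant. For $s>0$ the process visits only points with $\tau>\tau_1$. If $\tau_1\ge\Phi(R/2)$, none of these lies in $F$, by \eqref{near}. So let $\tau_1<\Phi(R/2)$. Then $|x_1|>R/2$ and $0<g(z_1)<\infty$. Put $h=g/g(z_1)$ and, for $0<\rho\le R/4$,
\[
\mathcal C_\rho=\{(\tau,x):\ \tau\le\tau_1+\Phi(\rho),\ |x-x_1|\le\rho\},\qquad M(\rho)=\sup_{\mathcal C_\rho}h .
\]
On $\mathcal C_\rho$ we have $|x|\ge R/4$ and $\tau\le\Phi(R)$. Hence $1\le M(\rho)<\infty$ by \eqref{far}.

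\emph{Step 1: a lower bound in terms of $M$.} Let $\zeta=(\tau',x')\in\Qb_R$ with $\tau'>\tau_1$, and put $r=\Psi(\tau'-\tau_1)\le R$. Every $(\tau,x)\in\mathcal C_{r/4}$ with $\tau>0$ satisfies
\[
r/2\le\Psi(\tau'-\tau)\le R\le4|x|,\qquad|x'-x|\le|x'-x_1|+r/4 .
\]
Lemma~\ref{harn} therefore gives
\begin{equation}\label{step1}
h(\zeta)\ge c\,e^{-C|x'-x_1|^2/r^2}M(r/4).
\end{equation}

\emph{Step 2: growth of $M$.} We claim that $h1_{\mathcal C_\rho}$ is harmonic for $\hat Z$ in $Q_\rho(z_1)$. Let $B$ be a closed ball around $z_0$ which is disjoint from $\Qb_\rho(z_1)$. By (P2), $g(\zeta)=\hat\E_\zeta[g(\hat Z_{\hat T_B});\hat T_B<\infty]$. Since $g(\hat Z_s)$ is a supermartingale, it follows that $g(\zeta)=\hat\E_\zeta g(\hat Z_\sigma)$ for all bounded stopping times $\sigma\le\hat T_B$. Moreover, $\hat Z$ stopped on leaving $Q_\rho(z_1)$ stays in $\mathcal C_\rho$. This proves the claim, and Lemma~\ref{holder} yields
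\begin{equation}\label{hhold}
|h(\zeta)-1|\le CM(\rho)\big(d(\zeta,z_1)/\rho\big)^\kappa,\qquad\zeta\in Q_\rho(z_1).
\end{equation}
Define
\[
\rho_0=\min\Big\{\frac R4,\ \inf\{d(\zeta,z_1):\ h(\zeta)\le\tfrac12\}\Big\}.
\]
By \eqref{hhold}, $\rho_0>0$. If $\rho_0<\rho\le R/4$, we insert into \eqref{hhold} points with $h\le\frac12$ whose distances from $z_1$ tend to $\rho_0$. Together with $M\ge1$ this shows that
\begin{equation}\label{step2}
M(\rho)\ge c\max\{1,(\rho/\rho_0)^\kappa\},\qquad0<\rho\le R/4 .
\end{equation}

\emph{Step 3: summation over the scales.} Put $r_i=2^i\rho_0$ for $i\in\mathbb Z$. Let $\zeta=(\tau',x')\in F$ with $\tau'>\tau_1$, and choose $i$ with $r_{i-1}<\Psi(\tau'-\tau_1)\le r_i$. By \eqref{step1} and \eqref{step2},
\[
2^{-\vartheta}\ge h(\zeta)\ge c\,2^{\kappa i_+}e^{-C|x'-x_1|^2/r_i^2}.
\]
As $\vartheta$ is large, we get $|x'-x_1|^2\ge c(\vartheta+i_+)r_i^2$. If $i<0$, then $d(\zeta,z_1)\ge\rho_0$ forces in addition $|x'-x_1|\ge\rho_0=2^{|i|}r_i$. In both cases
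\[
\tau'-\tau_1\le\Phi(r_i),\qquad|x'-x_1|\ge c\sqrt{\vartheta+|i|}\;r_i .
\]
By Lemma~\ref{hit}(a),
\[
\PP_{z_1}(T_F<\infty)\le C\sum_{i\in\mathbb Z}e^{-c\sqrt{\vartheta+|i|}}\le Ce^{-c\sqrt\vartheta}.\qedhere
\]
\end{proof}

\subsection{The final step}
We show that for every Borel set $F\subset\Sigma_R\cap\{\tau>0\}$ with $R\le1$,
\begin{equation}\label{shell}
c\,\W(F)\le\PP_{z_0}(T_F<\infty)\le2\,\W(F).
\end{equation}
By (P3), this contains Theorem~\ref{capthm}. The upper bound follows by summing \eqref{level}. For the lower bound we use the second moment method, as in probabilistic proofs of Wiener's test \cite{Lam}.

Choose compact sets $K_m\subset F\cap L_m$, only finitely many of them nonempty. Write $T_m=T_{K_m}$, $\hat T_m=\hat T_{K_m}$ and $q_m=\PP_{z_0}(T_m<\infty)$. For $m\ne m'$ put
\[
I(m,m')=\E_{z_0}\big[\PP_{Z_{T_m}}(T_{m'}<\infty);\,T_m<\infty\big].
\]
We claim that
\begin{equation}\label{pair}
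I(m,m')\le Ce^{-c\sqrt{|m-m'|}}\,(q_m+q_{m'}).
\end{equation}
Since $Z_{T_m}\in K_m$, we have
\begin{equation}\label{forward}
I(m,m')\le q_m\sup_{z\in K_m}\PP_z(T_{m'}<\infty).
\end{equation}
On the other hand, by (P3), (P2) and \eqref{level},
\begin{equation}\label{backward}
\begin{split}
I(m,m')&=\int\hat\E_\zeta\big[g(\hat Z_{\hat T_m});\hat T_m<\infty\big]\,d\pi_{K_{m'}}(\zeta)\\
&\le2^{m-m'+1}q_{m'}\sup_{\zeta\in K_{m'}}\hat\PP_\zeta(\hat T_m<\infty).
\end{split}
\end{equation}
Put $i=m-m'$. If $i$ is at most a fixed constant, in particular if $i<0$, then \eqref{backward} proves \eqref{pair}. So assume that $i$ is large.

\emph{Case 1: $2^m\le2^{i/2}b(R)$.} For $z\in K_m$ we have $\min\{g(z),b(R)\}\ge2^{m-i/2}$, whereas $g<2^{m-i+1}$ on $K_{m'}$. Lemma~\ref{maxlem} with $\vartheta=i/2-1$ and \eqref{forward} give \eqref{pair}.

\emph{Case 2: $2^m>2^{i/2}b(R)$.} By \eqref{far}, $K_m\subset\{\tau>\Phi(R/2)\}$. Since $\tau$ decreases along $\hat Z$, only points $\zeta=(\tau',y)\in K_{m'}$ with $\tau'>\Phi(R/2)$ matter in \eqref{backward}. For such $\zeta$ and any $(\tau,x)\in K_m$, \eqref{near} shows that
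\[
H(\Phi(R),|x|)\ge c\,2^iH(\Phi(R),|y|),
\]
and the right-hand side is finite. If $N\le3$ or $y=0$, this contradicts \eqref{Hgrow}, so there is nothing to prove. Otherwise \eqref{Hgrow} gives $|x|\le C2^{-i/(N-3)}|y|$. By Lemma~\ref{hit}(c) for $\hat Z$,
\[
\hat\PP_\zeta(\hat T_m<\infty)\le C\,2^{-i(N-2)/(N-3)}.
\]
Now \eqref{backward} gives $I(m,m')\le C2^{-i/(N-3)}q_{m'}$, which completes the proof of \eqref{pair}.

Let $Y$ be the number of indices $m$ with $T_m<\infty$. The sets $K_m$ are compact and disjoint, so no two of them are hit simultaneously. By the strong Markov property and \eqref{pair},
\[
\E_{z_0}Y^2\le\sum_mq_m+2\sum_{m\ne m'}I(m,m')\le C\sum_mq_m=C\,\E_{z_0}Y .
\]
The Cauchy--Schwarz inequality gives $(\E_{z_0}Y)^2\le\PP_{z_0}(Y>0)\,\E_{z_0}Y^2$. Hence
\[
\PP_{z_0}(T_F<\infty)\ge\PP_{z_0}(Y>0)\ge c\sum_mq_m\ge c\sum_m2^m\Cp(K_m).
\]
Taking the supremum over the sets $K_m$ proves \eqref{shell}.\hfill$\square$

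\section{Proof of Wiener's criterion}
Let $z_0\in\partial\Omega$. For $j\in\mathbb N_0$ put
\[
F_j=(\Sigma_{2^{-j}}\setminus\Omega)\cap\{\tau>0\},\qquad V_j(z)=\PP_z(Z_s\in F_j\mbox{ for some }s\ge0),\qquad p_j=V_j(z_0).
\]
By \eqref{level}, the subadditivity of hitting probabilities and \eqref{shell},
\begin{equation}\label{Wp}
\W\Big(\bigcup_{j\in J}F_j\Big)\le2\sum_{j\in J}\W(F_j)\le C\sum_{j\in J}p_j,\qquad J\subset\mathbb N_0 .
\end{equation}

\subsection{The boundary estimate}
\begin{lemma}\label{barrier}
There is $\ve=\ve(N,\nu,\Lambda,\mu)>0$ such that for all integers $0\le i_0\le i$ and all $z\in\Omega\cap\Qb_{2^{-i}}$,
\[
\PP_z\big(Z_{\sigma_\Omega}\notin\Qb_{2^{-i_0}}\big)\le3\exp\Big(-\ve\sum_{j=i_0}^{i-1}p_j\Big).
\]
\end{lemma}
\begin{proof}
The function $V_j$ is harmonic in $Q_{2^{-j-1}}$. Let $\zeta\in\Sigma_{2^{-j'}}$ with $j'\ge0$. Lemma~\ref{holder} for $j<j'$ and Lemma~\ref{hit}(d) for $j\ge j'$ give
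\begin{equation}\label{Vj}
\big|V_j(\zeta)-p_j1_{\{j<j'\}}\big|\le C2^{-\kappa|j-j'|}.
\end{equation}
For small $\ve>0$ define
\[
\lambda_{i_0}=1,\qquad\lambda_{j+1}=(1-\ve p_j)\lambda_j,\qquad w=1-\ve\sum_{j\ge i_0}\lambda_jV_j .
\]
Then $1-\ve\sum_{i_0\le j<j'}\lambda_jp_j=\lambda_{j'}$, and in particular $w(z_0)\ge0$. Also $\lambda_j\le(1-\ve)^{-|j-j'|}\lambda_{j'}$. If $\ve$ is small enough, \eqref{Vj} therefore yields, for $j'\ge i_0$,
\[
|w-\lambda_{j'}|\le C\ve\lambda_{j'}\sum_{j}\Big(\frac{2^{-\kappa}}{1-\ve}\Big)^{|j-j'|}\le\frac{\lambda_{j'}}2\qquad\mbox{on }\Sigma_{2^{-j'}} .
\]
The process started at $z$ stays in $\{\tau\ge-\Phi(1)\}$. On the part of this half-space outside $\Qb_{2^{-i_0}}$, Lemma~\ref{hit}(d) gives $V_j\le C2^{i_0-j}$. Hence $w\ge\frac12$ there if $\ve$ is small, and $w\ge0$ on the whole half-space.

Since $F_j\cap\Omega=\emptyset$, the strong Markov property gives $V_j(z)=\E_zV_j(Z_{\sigma_\Omega})$. By monotone convergence the same holds for $w$. Consequently
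\[
\tfrac12\,\PP_z\big(Z_{\sigma_\Omega}\notin\Qb_{2^{-i_0}}\big)\le w(z)\le\tfrac32\lambda_i\le\tfrac32\exp\Big(-\ve\sum_{j=i_0}^{i-1}p_j\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modthm}]
By Proposition~\ref{perron} and Lemma~\ref{barrier}, for $0\le i_0\le i$ and $z\in\Omega\cap\Qb_{2^{-i}}$,
\begin{equation}\label{dyadic}
|u_f(z)-f(z_0)|\le\sup_{\Qb_{2^{-i_0}}\setminus\Omega}|f-f(z_0)|+6\|f\|_\infty\exp\Big(-\ve\sum_{j=i_0}^{i-1}p_j\Big).
\end{equation}
Choose $i_0$ and $i$ with $2^{-i_0}\le R<2^{1-i_0}$ and $2^{-i-1}<r\le2^{-i}$. Since $p_j\le1$, \eqref{Wp} gives
\[
\W(E_{r,R})\le C\Big(2+\sum_{j=i_0}^{i-1}p_j\Big).
\]
If $i\ge i_0$, the theorem follows from \eqref{dyadic}. If $i<i_0$, then $\W(E_{r,R})\le C$ and the assertion is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Suppose that the series \eqref{wiener} diverges. Then $\sum_jp_j=\infty$ by \eqref{Wp}. In \eqref{dyadic} let first $i\to\infty$ and then $i_0\to\infty$. This shows that $z_0$ is regular.

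For the converse, let $T=T_{\R^{1+N}\setminus\Omega}$. We first observe that
\begin{equation}\label{irr}
\PP_{z_0}(T>0)>0\quad\mbox{implies that $z_0$ is irregular.}
\end{equation}
Indeed, take $f(z)=\min\{1,|z-z_0|\}$. By the Markov property and Proposition~\ref{perron},
\[
\E_{z_0}[u_f(Z_s);s<T]=\E_{z_0}[f(Z_T);s<T],\qquad s>0.
\]
As $s\downarrow0$, the right-hand side tends to $\E_{z_0}[f(Z_T);T>0]$. This is positive because $S$ is strictly increasing. If $z_0$ were regular, the left-hand side would tend to zero by dominated convergence.

Next we show that $g(Z_s)\to\infty$ as $s\downarrow0$, $\PP_{z_0}$-almost surely. By Lemma~\ref{hit}(a) and the Borel--Cantelli lemma, almost surely for all large $j$ we have $|X_s|\le j^{1/3}2^{-j}$ whenever $S_s\le\Phi(2^{-j})$. If in addition $S_s>\Phi(2^{-j-1})$, then \eqref{Glow} gives
\[
g(Z_s)\ge c\,e^{-Cj^{2/3}}b(2^{-j})\ge c\,e^{-Cj^{2/3}}2^{jN},
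\]
which tends to infinity with $j$.

Now suppose that the series \eqref{wiener} converges. By \eqref{level} there is $m_0$ such that
\[
\sum_{m\ge m_0}\PP_{z_0}\big(Z\mbox{ hits }(L_m\cap\Qb_1)\setminus\Omega\big)<1 .
\]
Since $\{g=\infty\}$ is not hit, with positive probability $Z$ never hits $\{\zeta\in\Qb_1\setminus\Omega:g(\zeta)\ge2^{m_0}\}$. But almost surely $Z_s\in\Qb_1$ and $g(Z_s)\ge2^{m_0}$ for all small $s>0$. Hence $\PP_{z_0}(T>0)>0$, and $z_0$ is irregular by \eqref{irr}.\hfill$\square$

\subsection{Application to cylindrical domains}
\begin{proof}[Proof of Corollary~\ref{cyl}]
Put $\beta_j=2^{j(N-2)}\cp(C_j)$. By \eqref{newton}, the integral of $G(z,(\cdot,y))$ over all times is at most $C|x-y|^{2-N}$ for a.a.\ $y$. By lower semicontinuity and Fatou's lemma, this holds for all $y$.

Let $J_j$ be the interval $\frac12\Phi(2^{-j})\le\tau\le\Phi(2^{-j})$. In the definition of $\Cp$, use a multiple of the product of Lebesgue measure on $J_j$ with the Newtonian equilibrium measure of $C_j$. This gives $\Cp(J_j\times C_j)\ge c\,\Phi(2^{-j})\cp(C_j)$. The set $J_j\times C_j$ lies in $F_j$, and $g\ge cb(2^{-j})$ on it by \eqref{near}. So (P3) yields $p_j\ge c\beta_j$. If $\sum_j\beta_j=\infty$, then $z_0$ is regular by \eqref{dyadic}.

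Suppose that $\sum_j\beta_j<\infty$. Mollify the equilibrium measure of a small neighbourhood of $C_j$. This produces a function $\psi_j\ge0$, supported in $\{|x|\ge2^{-j-2}\}$, with integral at most $\cp(C_j)+2^{-jN}$ and Newtonian potential equal to one on $C_j$. By \eqref{newton}, the excessive function $U\psi_j$ is at least $c$ on $\R\times C_j$ and at most $C(\beta_j+4^{-j})$ at $z_0$.

The probabilities that $X$ hits $C_j$ are therefore summable. So for some $j_0$, with positive probability $X$ avoids all $C_j$ with $j\ge j_0$. By Lemma~\ref{hit}(c) and the Markov property, $X$ almost surely never returns to $x_0$. Thus $\PP_{z_0}(T>0)>0$, and $z_0$ is irregular by \eqref{irr}.
\end{proof}

\end{document}
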